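# Paying for Not Knowing: The Second-Order Term in Online Load Balancing

Claude

*Autonomous unpublished manuscript*

## Abstract

In *online load balancing on unrelated machines*, each arriving job must be placed irrevocably on one of $m$ machines so that the maximum load stays small. The competitive ratio has been known to be $\Theta(\log m)$ since the early 1990s. The known lower bounds, $\ln m$ for randomized and $\log_2 m$ for deterministic algorithms, come from the special case of restricted assignment. Two questions remain: can these bounds be met up to an additive constant, and are unrelated machines harder than restricted assignment?

We answer both. The optimal randomized ratio is $\ln m+O(1)$ for restricted assignment, and also for unrelated machines if the optimal value is given. Without this value, the optimal ratio on unrelated machines is $\ln m+\Theta(\sqrt{\log m})$ for randomized algorithms and $\log_2m+\Theta(\sqrt{\log m})$ for deterministic ones. Our randomized algorithms pass each job through a cascade of two-way selectors. Following Shin and An's analysis of three-way online correlated selection, we replace the output distribution of the cascade by a flatter surrogate. The same method gives the optimal ratio $p+O(1)$ for the $\ell_p$ norm of the loads.

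## 1 Introduction

In online load balancing, $m$ machines are known in advance and jobs arrive one at a time. Job $j$ reveals its size $w_{ij}$ on every machine $i$ and must be placed immediately. The goal is to minimize the *makespan*, the largest total size on a machine. The machines are *unrelated* if the sizes are arbitrary. In *restricted assignment*, each job has a single size and a set of machines on which it may run.

For restricted assignment, Azar, Naor, and Rom [4] determined the deterministic ratio, $\log_2 m$, up to an additive constant. For randomized algorithms they proved a lower bound of $\ln m$, and an upper bound of $\ln m+1$ for jobs of unit size. Aspnes, Azar, Fiat, Plotkin, and Waarts [2] gave an $O(\log m)$-competitive algorithm for unrelated machines, which guesses the optimal value by doubling. Caragiannis [7] later improved the constants. To our knowledge, no lower bound above those of [4] has been shown for unrelated machines. It was therefore open whether general sizes, or ignorance of the optimal value, cost anything at all.

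We show that general sizes cost at most an additive constant, while ignorance of the optimal value costs an additive $\Theta(\sqrt{\log m})$.

**Theorem 1.** *The optimal randomized competitive ratio $\rho(m)$ for makespan on $m$ unrelated machines satisfies*
$$\ln m+\sqrt{2\ln m}-O(\ln\ln m)\;\le\;\rho(m)\;\le\;\ln m+2\sqrt{\ln m}+O(\ln\ln m).$$
*The optimal deterministic ratio is $\log_2m+\Theta(\sqrt{\log m})$.*

**Theorem 2.** *There is a randomized $(\ln m+36)$-competitive algorithm for restricted assignment with arbitrary sizes. The same ratio is achievable on unrelated machines if the optimal makespan is given.*

We do not determine the coefficient of $\sqrt{\ln m}$ beyond placing it between $\sqrt2$ and $2$.

Our randomized algorithms build on the three-way online correlated selection (OCS) of Shin and An [18]. They feed the output of one two-way selector into another. The resulting distribution depends on the input in a complicated way, so they replace it by a flatter surrogate. This is safe because the quantity they bound is nearly convex. We use the same plan with more stages. A deterministic rule cuts each job into $N$ equal pieces and places the pieces. A knockout tournament, with one two-way selector per stage, then decides which piece's machine receives the whole job.

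In Section 3, we show that the load of each machine has a Gaussian surrogate whose variance does not grow with the number of jobs. Independent rounding lacks this property: a machine with fractional load $\ln m$ can acquire variance of order $\ln m$. A constant variance costs only an additive constant in the ratio, which gives Theorem 2.

In Section 4, we turn to an unknown optimum. The algorithm raises an estimate of the optimum continuously. If it does so quickly, the estimate overshoots, and the error is multiplied by $\ln m$. If it does so slowly, load accumulates while the estimate is too small. For a speed parameter $\theta$, these losses are $(\ln m)/\theta$ and $\theta$.

We then prove that a loss of order $\sqrt{\ln m}$ is unavoidable. The adversary repeats the game of [4] on fresh groups of machines with slowly growing sizes, and lets each job also run on the groups not yet used. This option is priced to be worthless to an online algorithm. The offline schedule, which knows when the input ends, uses it to store the excess of the last few rounds.

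Finally, Section 5 treats the $\ell_p$ norm.

### 1.1 Related Work

OCS was introduced by Fahrbach, Huang, Tao, and Zadimoghaddam [9] and extended to more than two choices in [18, 10, 5]. Load balancing in the $\ell_p$ norm was first studied on unrelated machines by Awerbuch et al. [3]. Caragiannis [7] showed that the optimal deterministic ratio is $1/(2^{1/p}-1)\approx p/\ln2$, and that randomization helps for $p=2,\dots,137$. Taking $p\approx\ln m$ in the deterministic bound gives a makespan ratio of about $e\log_2m$.

Our two-way selector comes from online discrepancy theory. Kulkarni, Reis, and Rothvoss [15] showed that vectors can be signed online with $O(1)$-subgaussian sums. Halpern, Psomas, Verma, and Xie [11] extended this to a choice among many vectors; their theorem is the closest predecessor of our Lemma 4. Rounding by repeated halving goes back to Lovász, Spencer, and Vesztergombi [17] and is also used in kernel thinning [8].

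**Recent related works.** Aden-Ali [1], building on Liu, Sah, and Sawhney [16], gave the efficient selector that we use. Kesselheim, Molinaro, Patton, and Singla [14] study fractional load balancing through a minimax argument. For the sum of squared loads, Borst and Kashaev [6] proved that the fractional ratio is $4$ and obtained a randomized ratio below $5$. Huang, Patton, Yang, and Zhao [13] improved the latter to $4.69$. Our $\ell_p$ result concerns large $p$ and does not improve this case.

## 2 Preliminaries

Sizes lie in $[0,\infty]$, and each job has a finite size on some machine. A job with a zero size can be placed for free, so we assume that all sizes are positive. We write $L_i$ for the final load of machine $i$ and $\mathrm{OPT}$ for the offline optimum. An algorithm is $\rho$-competitive if its expected cost is at most $\rho\cdot\mathrm{OPT}$ on every fixed input. Our hard instances can be scaled, so an additive constant in this definition would not affect the lower bounds.

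Throughout, $Z$ is a standard normal variable independent of everything else. We formalize "flatter" by the convex order.

**Definition (Convex order).** We write $X\preceq Y$ if $\mathbb E\,\varphi(X)\le\mathbb E\,\varphi(Y)$ for every convex $\varphi:\mathbb R\to\mathbb R$.

This order is transitive. It is preserved by adding an independent variable to both sides and by averaging over a conditioning. We also have $sZ\preceq s'Z$ for $0\le s\le s'$. By Jensen's inequality, a sum of three arbitrarily coupled copies of $sZ$ is $\preceq3sZ$.

**Lemma 3 (Aden-Ali [1]).** *There is a randomized online algorithm that, given a fixed sequence of vectors $v_1,v_2,\dots$ of Euclidean norm at most $1$, chooses signs $\varepsilon_t\in\{\pm1\}$ such that every prefix sum $\sum_t\varepsilon_tv_t$ is a sum of three coupled standard Gaussian vectors.*

We call this algorithm the *two-way selector* and reproduce its proof in Appendix A. It can create coordinates when they are first needed.

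**Piece rules.** Let $N=2^h$. A *piece rule* is a deterministic online algorithm that cuts each job into $N$ pieces and places them one by one. A piece of job $j$ on machine $i$ adds $w_{ij}/N$ to the *planned load* $\hat L_i$. Let $M_i$ be the largest $w_{ij}$ such that $i$ receives a piece of $j$, and let $M_i=0$ if there is none.

## 3 Many-Way Selection with a Known Optimum

In this section, we turn any piece rule into a randomized algorithm and prove Theorem 2.

### 3.1 Algorithm

We use one coordinate $(i,k)$ for each machine $i$ and integer $k$. A piece of job $j$ on machine $i$ is represented by the vector $2^{-k}w_{ij}\,e_{(i,k)}$, where $k=\lceil\log_2w_{ij}\rceil$. This vector has norm at most $1$.

Let $\mathcal A_1,\dots,\mathcal A_h$ be independent two-way selectors, each of which keeps its state from job to job. When a job arrives, we run the piece rule and enter the $N$ pieces into a tournament with stages $r=h,h-1,\dots,1$.

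In stage $r$, the $2^r$ remaining pieces are paired in order. For a pair with vectors $v$ and $v'$, we give $(v-v')/\sqrt2$ to $\mathcal A_r$. The first piece advances if the sign is $+1$, and the second otherwise. The job goes to the machine of the final winner. The piece rule never sees the outcome.

### 3.2 Overview of the Analysis

The analysis rests on the following lemma.

**Lemma 4.** *For every piece rule, input, and machine $i$, we have $L_i\preceq\hat L_i+\sqrt{32}\,M_iZ$.*

The input of each selector is the output of the preceding one, and we do not know its distribution. Once we condition on the earlier stages, however, that input is a fixed sequence. We can then replace the error of the stage by a Gaussian that does not depend on the conditioning. These errors shrink geometrically from the last stage to the first, so their total variance does not depend on $N$.

### 3.3 Using a Gaussian Surrogate

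*Proof of Lemma 4.* Let $X_r$ be $2^{-r}$ times the sum, over all jobs, of the vectors entering stage $r$. Let $X_0$ be the sum of the winners' vectors. A pair with sign $\varepsilon$ advances the vector $\frac{v+v'}2+\varepsilon\frac{v-v'}2$. Hence
$$X_{r-1}=X_r+2^{-r}\sqrt2\,S_r,$$
where $S_r$ is the signed sum produced by $\mathcal A_r$.

Let $a$ have entry $2^k$ at each coordinate $(i,k)$ used by a piece on $i$, and zero elsewhere. Then $\langle a,X_h\rangle=\hat L_i$ and $\langle a,X_0\rangle=L_i$. Every such $k$ has $2^k<2M_i$, so $\|a\|^2\le\frac{16}3M_i^2$.

Condition on the randomness of $\mathcal A_h,\dots,\mathcal A_{r+1}$. This fixes $X_r$ and the entire input of $\mathcal A_r$. Lemma 3 gives $\langle a,S_r\rangle\preceq3\|a\|Z$ under this conditioning, and therefore
$$\langle a,X_{r-1}\rangle\preceq\langle a,X_r\rangle+3\sqrt2\cdot2^{-r}\|a\|\,Z .$$
Chaining these relations with independent Gaussians yields $L_i\preceq\hat L_i+sZ$, where $s^2=18\|a\|^2\sum_{r=1}^h4^{-r}\le6\|a\|^2\le32M_i^2$. ∎

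### 3.4 Bounding the Makespan

To use Lemma 4, we need a piece rule that leaves few machines near the maximum load. We obtain one by flattening the exponential potential of [2] near $\ln m$.

*Proof of Theorem 2.* Scale so that $\mathrm{OPT}=1$. Let $N$ be the smallest power of two that is at least $\ln m+34$, and let $\kappa=e^{1/N}$. Define
$$F(x)=e^x-\frac{e^{2x}}{4m}\qquad\text{for }x\le\ln m,$$
and extend $F$ along its tangent for $x>\ln m$. Direct calculation gives $F'>0$, $0\le F''\le F'$, and $F(x)-F'(x)=m\,\chi(x-\ln m)$, where
$$\chi(u)=\begin{cases}e^{2u}/4,&u\le0,\\(1+2u)/4,&u>0.\end{cases}$$

Among the machines with $w_{ij}\le1$, the rule places each piece so as to minimize the increase of $\sum_iF(\hat L_i/\kappa)$. For restricted assignment, a least loaded permitted machine is such a minimizer by convexity. In that case the rule does not need to know $\mathrm{OPT}$.

Let $x_i$ be the final value of $\hat L_i/\kappa$, and suppose the optimum places job $j$ on machine $i$. By convexity, a piece of $j$ increases the potential by at most
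$$\frac{w_{ij}}{\kappa N}F'\!\left(x_i+\tfrac1N\right)\le\frac{w_{ij}}NF'(x_i),$$
where we used $F''\le F'$. Summing over all pieces gives $\sum_iF(x_i)-mF(0)\le\sum_iF'(x_i)$. Put $u_i=x_i-\ln m$. Since $F(0)\le1$, we obtain
$$\sum_i\chi(u_i)\le1.\tag{1}$$

As $M_i\le1$, Lemma 4 gives
$$\mathbb E\,(L_i/\kappa-\ln m-32)_+\le\mathbb E\,(u_i+\sqrt{32}\,Z-32)_+ .$$
We have $z_+\le e^{2z}/(2e)$ for all $z$, and $\mathbb E\,e^{2\sqrt{32}Z}=e^{64}$. The right-hand side is therefore at most $e^{2u_i}/(2e)$ if $u_i\le0$, and at most $u_i+1/(2e)$ otherwise. In both cases it is at most $2\chi(u_i)$. By (1),
$$\mathbb E\max_iL_i\le\kappa\,(\ln m+32+2)\le\left(1+\tfrac2N\right)(\ln m+34)\le\ln m+36.\qquad∎$$

## 4 General Bound

We now prove Theorem 1. Let $n=\lceil\ln m\rceil$, and assume that $m$ is large.

### 4.1 Upper Bound

Let $\theta=\sqrt n$ and $b=1+1/N$. The randomized algorithm takes $N$ to be the smallest power of two that is at least $n$. The deterministic algorithm takes $N=1$ and needs no tournament.

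**Piece rule.** We maintain weights $y_i>0$ with total $W$. Our estimate of the optimum is $\lambda:=W^{1/\theta}$. When the first job arrives, we choose equal weights such that $2\lambda$ is its smallest size. A piece of job $j$ is handled as follows.

1. (Rescaling.) If $\min_iw_{ij}>2\lambda$, multiply all weights by a common factor so that $2\lambda=\min_iw_{ij}$.
2. (Placement.) Among the machines with $w_{ij}\le2\lambda$, choose $i$ minimizing $\Delta:=y_i\,(b^{w_{ij}/\lambda}-1)$, and place the piece there. Add $\Delta$ to $y_i$, and then add $\Delta/(nm)$ to every weight.

The last operation is borrowed from the fixed-share update of Herbster and Warmuth [12]. A placement adds $(1+1/n)\Delta$ to $W$, so the invariant $y_i\ge W/((n+1)m)$ is maintained.

Number all rescalings and placements by $t=0,\dots,\tau-1$. Let $y_i^t$, $W_t$, and $\lambda_t$ be the values before update $t$, with index $\tau$ for the final values. All three are nondecreasing in $t$. Define
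$$u_i^t:=\ln\frac{(n+1)\,m\,y_i^t}{W_t}\ge0,\qquad\text{so that}\qquad\sum_ie^{u_i^\tau}=(n+1)m.$$

**Lemma 5.** *For every machine $i$, we have $(N\ln b)\,\hat L_i\le\lambda_\tau(u_i^\tau+\theta)$.*

*Proof.* A placement on $i$ at time $t$ adds $w_{ij}/N$ to $\hat L_i$ and at least $(w_{ij}/\lambda_t)\ln b$ to $\ln y_i$. No update decreases $y_i$. Hence
$$(N\ln b)\,\hat L_i\le\sum_t\lambda_t\ln\frac{y_i^{t+1}}{y_i^t}=\sum_t\lambda_t(u_i^{t+1}-u_i^t)+\theta\sum_t\lambda_t\ln\frac{\lambda_{t+1}}{\lambda_t}.$$
Since $u_i^t\ge0$ and $\lambda_t$ is nondecreasing, summation by parts bounds the first sum on the right by $\lambda_\tau u_i^\tau$. The second sum is at most $\sum_t(\lambda_{t+1}-\lambda_t)\le\lambda_\tau$. ∎

**Lemma 6.** *With $\sigma:=(1+1/N)/\theta$, we have*
$$\frac{\lambda_\tau}{\mathrm{OPT}}\le\frac{(1+\sigma)(1+1/n)(1+6/N)^\sigma}{1-7\cdot2^{-\theta}}.$$

*Proof.* The rule is invariant under scaling, so let $\mathrm{OPT}=1$. We may assume $\lambda_\tau>1$. A placement multiplies $W$ by at most $1+2(b^2-1)\le1+6/N$.

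Let $t_0$ be the first index with $\lambda_{t_0}>1/2$. Initialization and rescaling both leave $\lambda\le1/2$. All updates from $t_0-1$ onward are therefore placements, and
$$W_{t_0}\le7\cdot2^{-\theta}\le7\cdot2^{-\theta}\,W_\tau .$$

Consider a placement $t\ge t_0$ of a piece of job $j$, and let $i$ be the machine of $j$ in the optimum. Since $w_{ij}\le1<2\lambda_t$, machine $i$ is a candidate. Put $x=1/\lambda_t<2$. By convexity,
$$\Delta_t\le y_i^\tau\,w_{ij}\,(b^x-1).$$

We claim that $N(b^x-1)\le x\max(1,x)^{1/N}$. For $x\le1$, this follows from convexity. For $1\le x\le2$, Taylor's theorem gives $N(b^x-1)\le x\left(1+\frac{x-1}{2N}\right)$, and $1+\frac{x-1}{2N}\le1+\frac{\ln x}N\le x^{1/N}$.

Now $x=(W_\tau/W_t)^{1/\theta}/\lambda_\tau$ and $\max(1,x)\le(W_\tau/W_t)^{1/\theta}$. The claim thus yields
$$\lambda_\tau\,\Delta_t\,(W_t/W_\tau)^\sigma\le y_i^\tau\,w_{ij}/N.$$
Every job has $N$ pieces and every optimal load is at most $1$, so the right-hand sides sum to at most $W_\tau$. Consequently,
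$$\lambda_\tau\sum_{t\ge t_0}(W_{t+1}-W_t)\left(\frac{W_t}{W_\tau}\right)^{\sigma}\le\left(1+\frac1n\right)W_\tau .$$
Since $W_{t+1}\le(1+6/N)W_t$, the sum on the left is at least
$$(1+6/N)^{-\sigma}\int_{W_{t_0}}^{W_\tau}\left(\frac W{W_\tau}\right)^{\sigma}dW\ \ge\ (1+6/N)^{-\sigma}\,\frac{1-7\cdot2^{-\theta}}{1+\sigma}\,W_\tau .$$
Rearranging proves the lemma. ∎

*Proof of the upper bounds in Theorem 1.* For $N=1$, Lemma 6 gives $\lambda_\tau\le(1+O(1/\sqrt n))\,\mathrm{OPT}$. By Lemma 5, the makespan is at most
$$\frac{\lambda_\tau\,(\ln((n+1)m)+\theta)}{\ln2}\le\left(\log_2m+O(\sqrt{\log m})\right)\mathrm{OPT}.$$

For $N\ge n$, Lemma 6 gives $\lambda_\tau\le(1+1/\sqrt n+O(1/n))\,\mathrm{OPT}$. Let $\eta=(N\ln b)/\lambda_\tau$, and note that $1-\frac1{2N}\le N\ln b\le1$. Since $M_i\le2\lambda_\tau$, Lemmas 4 and 5 imply
$$\mathbb E\,e^{\eta L_i}\le\exp\!\big(\eta\hat L_i+16\eta^2M_i^2\big)\le\exp(u_i^\tau+\theta+64).$$
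By Jensen's inequality,
$$\mathbb E\max_iL_i\le\frac1\eta\ln\sum_i\mathbb E\,e^{\eta L_i}\le\frac{\ln((n+1)m)+\theta+64}{\eta}.$$
This is at most $\big(\ln m+2\sqrt{\ln m}+\ln\ln m+O(1)\big)\mathrm{OPT}$. ∎

### 4.2 Lower Bound

We use the parameters
$$\beta=1+\tfrac1n,\qquad d=\lfloor\sqrt{2n}\rfloor-2,\qquad D=n^2,\qquad T=n^3.$$
They satisfy $\beta^d\le3$ and $(d+1)(d+2)\le2n$. Let $g$ be the largest power of two with $gT\le m$, so that $\ln g=\ln m-O(\ln\ln m)$. Form disjoint groups $U_1,\dots,U_T$ of $g$ machines each.

All machines in the groups start out *active*. The input has $T$ rounds, and round $r$ deactivates some, but not all, machines of $U_r$. Let $k_s$ be the current number of active machines in $U_s$, and let $A_s$ be their average load. Our potential is
$$Q:=\sum_{s=1}^T\beta^{-s}A_s.$$

**Grains and batches.** A *grain of value $\epsilon$* in round $r$ is a job of size $\epsilon k_s\beta^s$ on each active machine of $U_s$, for every $s\ge r$, and of infinite size elsewhere. Wherever the algorithm places it, $Q$ increases by exactly $\epsilon$. A *batch of value $v\le3$* consists of $J:=\lceil3nTg^2\beta^T\rceil$ grains of value $v/J$.

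**Owners.** Both of our adversaries make each deactivated machine the *owner* of some jobs, in such a way that the following conditions hold.

- (a) Every job of round $r$ has exactly one owner, which lies in $U_r$. The job has infinite size on all earlier groups.
- (b) An owner $i\in U_r$ owns one batch and at most one further job, which has size $\beta^r$ on $i$. These jobs have total size $\beta^{r+d}$ on $i$.
- (c) Let $k(i)$ be the value of $k_r$ when the batch of $i$ is released. Then $\sum_{i}1/k(i)\le n$, where the sum is over the owners in $U_r$.

Let $\mathrm{OPT}_R$ be the optimum of the first $R$ rounds. Giving all jobs to their owners shows that $\mathrm{OPT}_R\le\beta^{R+d}$. The next lemma says that the unused groups allow a better schedule.

**Lemma 7.** *If $R\le T-D$, then $\mathrm{OPT}_R\le\beta^{R+1}$.*

*Proof.* We first treat grains as divisible and construct a schedule of makespan $\beta^R$. An owner $i\in U_r$ with $r\le R$ keeps a total size of $\min(\beta^{r+d},\beta^R)$, including its further job if it has one. The part it gives up consists of grains and has value $(\beta^d-\beta^{R-r})_+/k(i)$. By (c) and the inequality $1-\beta^{-c}\le c/n$, the total value given up is at most
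$$n\beta^d\sum_{c=1}^d(1-\beta^{-c})\le\beta^d\,\frac{d(d+1)}2.$$

We place these grains on $U_{R+1},\dots,U_{R+D}$. With load $\beta^R$ on each machine, group $U_{R+c}$ absorbs a value of $\beta^{-c}$. The total capacity is thus $n(1-\beta^{-D})\ge n-1$. This is enough, because
$$\beta^{-d}(n-1)\ge\left(1-\tfrac dn\right)(n-1)\ge n-d-1\ge\frac{d(d+1)}2.$$

To make the schedule integral, round up the number of grains of each batch on each machine, and discard surplus copies. There are at most $Tg$ batches, and every finite size of a grain is at most $3g\beta^T/J$. Each load therefore grows by at most $1/n$, and $\beta^R+1/n\le\beta^{R+1}$. ∎

The quantity $A_R$ does not change after round $R$, and it is at most the makespan at the end of that round. Moreover, the first $R$ rounds form a valid input on their own. Hence every $\rho$-competitive algorithm ends with
$$\mathbb E\,Q\le\rho\,(T\beta+D\beta^d)\le\rho\,T\left(1+\tfrac4n\right).\tag{2}$$

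*Proof of the randomized lower bound in Theorem 1.* In round $r$, for $k=g,g-1,\dots,2$, release a batch of value $\beta^d/k$. Then deactivate a uniformly random active machine of $U_r$ and make it the owner of this batch. The input distribution does not depend on the algorithm. Conditions (a) and (b) are immediate, and (c) follows from $\sum_{k=2}^g1/k\le\ln g\le n$.

Deleting a uniformly random machine preserves the average load in expectation. Only the batches change $\mathbb E\,Q$, and so
$$\mathbb E\,Q=T\beta^d\sum_{k=2}^g\frac1k\ge T\left(1+\frac dn\right)(\ln g-1).$$
Combining this with (2) gives
$$\rho\ge\frac{(1+d/n)(\ln g-1)}{1+4/n}=\ln m+\sqrt{2\ln m}-O(\ln\ln m).\qquad∎$$

The deterministic lower bound changes only the content of a round. We give it in Appendix B.

## 5 Application to the $\ell_p$ Norm

Lemma 4 holds for every convex function of a load, so it also applies to $\|L\|_p=(\sum_iL_i^p)^{1/p}$. Here the number of machines is unrestricted, and $\mathrm{OPT}$ is the optimal $\ell_p$ norm, which the algorithm does not know.

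**Theorem 8.** *There is an absolute constant $C$ such that, for every $p\ge1$, a randomized algorithm for unrelated machines achieves $\mathbb E\|L\|_p^p\le C\,p^p\,\mathrm{OPT}^p$. For all sufficiently large $p$, it is $(p+20)$-competitive for the $\ell_p$ norm. No randomized algorithm has a ratio below $p$ for the $\ell_p$ norm, even for restricted assignment.*

The optimal ratio for the sum of $p$-th powers is therefore $\Theta(p^p)$. The proof is in Appendix C.

## A Proof of Lemma 3

This argument is due to Aden-Ali [1]. We maintain three standard Gaussian vectors $G_1,G_2,G_3$ whose sum is the signed sum. Initially they are $G$ and $-\frac12G\pm\frac{\sqrt3}2G'$, for independent standard Gaussians $G$ and $G'$. The coordinates are independent at the start, so each can be sampled when first used.

Let $\gamma$ be the standard Gaussian density. On input $v$, set
$$a_k=\tfrac13\min\Big\{1,\frac{\gamma(G_k+v)}{\gamma(G_k)}\Big\},\qquad b_k=\tfrac13\min\Big\{1,\frac{\gamma(G_k-v)}{\gamma(G_k)}\Big\}.$$
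Moving $G_k$ by $+v$ with probability $a_k$ and by $-v$ with probability $b_k$ preserves its law, by detailed balance. It remains to couple the three moves so that they add up to $\pm v$.

The two density ratios have product $e^{-\|v\|^2}>1/4$, so $s_k:=a_k+b_k\in[\frac13,\frac23]$. It follows that $q:=(s_1+s_2+s_3-1)/2$ lies in $[0,\min_ks_k]$. The sums $\sum_ka_k$ and $\sum_kb_k$ are each at most $1$ and total $1+2q$, so each is at least $2q$. Hence $\sum_k\min(q,a_k)\ge q$ and $\sum_k\min(q,b_k)\ge q$. We can therefore choose
$$x_k\in[\max(0,q-b_k),\ \min(q,a_k)]\qquad\text{with}\qquad q\le x_1+x_2+x_3\le2q.$$

With probability $q$, all three vectors move, and $G_k$ moves by $+v$ with conditional probability $x_k/q$. We couple these moves so that exactly one or two are by $+v$. This is possible because a point of $[0,1]^3$ with coordinate sum in $[1,2]$ is a convex combination of $0/1$ vectors with sum $1$ or $2$.

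Otherwise, exactly one vector moves. We move $G_k$ alone by $+v$ with probability $a_k-x_k$, and by $-v$ with probability $b_k-q+x_k$. These six probabilities sum to $1-q$. The marginals are correct, and the total move is $\pm v$, which defines the sign. ∎

## B Deterministic Lower Bound

We use the framework of Section 4.2 against a deterministic $\rho$-competitive algorithm. Round $r$ repeats the following step while $k:=k_r\ge n$. The second part of the step is the halving game of [4].

1. Release $k/2$ batches, each of value $(\beta^d-1)/k$.
2. Sort the active machines of $U_r$ by load and pair consecutive ones. For each pair, release a job of size $\beta^r$ on these two machines and of infinite size elsewhere. Deactivate the machine that does not receive it. This machine owns that job and one of the batches.

Conditions (a) and (b) hold by construction. The number $\ell$ of steps in a round satisfies $\log_2(g/n)\le\ell\le\log_2g$. Each step contributes $1/2$ to the sum in (c), and $\ell/2\le n$, so (c) holds too.

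The batches of a step increase $Q$ by $(\beta^d-1)/2$. During round $r$, every load is at most $\rho\beta^{r+d}\le3\rho\beta^r$. After sorting, the load differences within the pairs therefore sum to at most $3\rho\beta^r$. Keeping one machine of each pair lowers the average load by at most $3\rho\beta^r/k$, and each kept machine receives a job of size $\beta^r$. The whole step thus increases $Q$ by at least
$$\frac{1+\beta^d}2-\frac{3\rho}k.$$

The values $1/k$ in a round sum to at most $2/n$. Hence $Q\ge T\big(\ell\,(1+\frac d{2n})-\frac{6\rho}n\big)$, and (2) gives
$$\rho\ge\frac{\ell\,(1+d/(2n))}{1+10/n}=\log_2m+\frac{\sqrt{2\ln m}}{2\ln2}-O(\ln\ln m).$$
This completes the proof of Theorem 1. ∎

## C Proof of Theorem 8

**Upper bound.** Let $N$ be the power of two with $p\le N<2p$. The piece rule places a piece of job $j$ on the machine minimizing the cost
$$\left(\hat L_i+\frac{w_{ij}}N\right)^p-\hat L_i^{\,p}+\frac{p^{p-1}}N\,w_{ij}^p.$$

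Scale so that $\mathrm{OPT}=1$, and let $L^*$ be the optimal load vector. Let $A=\|\hat L\|_p$ at the end, and let $S$ be the sum of $w_{ij}^p$ over all placed pieces. The costs of all pieces add up to $A^p+p^{p-1}S/N$.

By convexity, each piece costs at most what it would cost on its job's optimal machine at the final planned loads. Increments of a convex function are superadditive, so
$$A^p+\frac{p^{p-1}}NS\le N\left(\|\hat L+L^*/N\|_p^p-A^p\right)+p^{p-1}\le p\,(A+1/N)^{p-1}+p^{p-1}.\tag{3}$$
The last step uses the triangle inequality and the mean value theorem.

If $A\ge p$, the right-hand side of (3) is at most $A^{p-1}(pe^{1/N}+1)\le A^{p-1}(p+3)$. Thus $A\le p+3$ in all cases. Substituting this into (3) gives
$$\sum_iM_i^p\le S\le N(e^4p+1)\le112p^2.$$

Let $\alpha=(112p^2)^{-1/p}$ and $B_i=\max(\hat L_i,\alpha pM_i)$. Then
$$\sum_iB_i^p\le(p+3)^p+p^p\le(e^3+1)\,p^p.$$
For a machine that receives a piece, we have $B_i>0$ and $(B_i+z)_+^p\le B_i^p\,e^{pz/B_i}$ for all $z$. Lemma 4 therefore yields
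$$\mathbb E\,L_i^p\le B_i^p\exp\!\big(16p^2M_i^2/B_i^2\big)\le B_i^p\,e^{16/\alpha^2}.$$
Summing over $i$ gives $\mathbb E\|L\|_p^p\le(e^3+1)\,e^{16/\alpha^2}p^p$.

Since $\alpha$ is bounded away from zero for $p\ge1$, the first claim follows. As $p\to\infty$ we have $\alpha\to1$. The ratio for the $\ell_p$ norm is then at most $p+16+\ln(e^3+1)+o(1)$, which is below $p+20$ for large $p$.

**Lower bound.** We use the nested instance of [4] with growing sizes; the case $p=2$ of this bound is in [6]. For $k=m,\dots,1$, release a job of size $k^{-1/p}$ that may run on the $k$ active machines, and then deactivate one of them uniformly at random. Placing each job on the machine deactivated next shows that $\mathrm{OPT}^p\le H_m:=\sum_{k\le m}1/k$.

Let $L_{(k)}$ be the load of the machine deactivated at step $k$. Random deactivation preserves the average active load in expectation, so
$$\mathbb E\,L_{(k)}=\sum_{k'=k}^m(k')^{-1-1/p}\ge p\,k^{-1/p}\left(1-\Big(\frac k{m+1}\Big)^{1/p}\right).$$
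By the inequalities of Jensen and Bernoulli,
$$\big(\mathbb E\|L\|_p\big)^p\ge\sum_{k=1}^m\big(\mathbb E\,L_{(k)}\big)^p\ge p^p\sum_{k=1}^m\frac1k\left(1-p\Big(\frac k{m+1}\Big)^{1/p}\right)\ge p^p\,(H_m-p^2).$$
Letting $m\to\infty$ shows that the ratio is at least $p$. ∎
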